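\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\ucd}{\underline{\operatorname{cd}}}
\newcommand{\ugd}{\underline{\operatorname{gd}}}
\newcommand{\e}{\underline{\mathrm E}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\SO}{\operatorname{SO}}

\title{Spines of minimal dimension for Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K20, 20J05, 57Q91}

\begin{document}

\begin{abstract}
We prove that the Teichm\"uller space of every hyperbolic surface of finite type, orientable or not, has a cocompact spine which is equivariant for the extended mapping class group and whose dimension is the virtual cohomological dimension of that group.
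\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a surface of negative Euler characteristic, obtained by removing $n\ge0$ points from a closed connected surface $\bar S$ of genus $g$. We write $S=S_{g,n}$ if it is orientable and $S=N_{g,n}$ if it is not. Let $\Gamma(S)$ be the group of isotopy classes of \emph{all} homeomorphisms of $S$, so that its elements may permute the punctures and reverse the orientation. The Teichm\"uller space $\T(S)$ is an $\e\Gamma(S)$. Here an $\e G$ is a $G$-CW-complex with finite stabilizers in which every finite subgroup has contractible fixed set, and the least dimension of an $\e G$ is denoted by $\ugd(G)$.

By a \emph{spine} of a $G$-space we mean an equivariant strong deformation retract which has an invariant triangulation with finitely many orbits of simplices. A spine of $\T(S)$ is a cocompact $\e\Gamma(S)$, so its dimension is at least $\ugd(\Gamma(S))\ge\vcd(\Gamma(S))$. This paper is about whether these two bounds are attained.

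Aramayona and Mart\'inez-P\'erez \cite{AMP} proved that $\ugd=\vcd$ for the orientation-preserving pure mapping class group of $S_{g,n}$. Colin, Jim\'enez Rolland, Le\'on \'Alvarez and S\'anchez Salda\~na \cite{CJLS2} extended this to mapping classes that permute the punctures. For non-orientable surfaces the equality is due to Hidber, S\'anchez Salda\~na and Trujillo-Negrete \cite{HST} in the closed case and to \cite{CJLS4} in the punctured case, with five surfaces left open: $N_{4,0}$, $N_{5,0}$, $N_{1,4}$, $N_{1,5}$ and $N_{2,2}$. The models provided by these results are abstract complexes, and are not found inside $\T(S)$.

Less is known about spines. If $S$ has exactly one puncture, Harer's spine \cite{harer} and its non-orientable version \cite{CJLS3} have dimension $\vcd(\Gamma(S))$. For $S_{g,n}$ with $g\ge1$ and $n\ge2$, however, Harer's spine has one dimension too many, and it is not invariant under all permutations of the punctures \cite{CJLS1}. For $S_{g,0}$ and the orientation-preserving group, the existence of a spine of dimension $4g-5$ is Question 1 of Bridson and Vogtmann \cite{BV}. Ji \cite{ji} found spines of positive codimension, and a preprint of Irmer \cite{irmer} gives an affirmative answer by retracting Thurston's spine; see also \cite{ACIS} for genus two. We settle the problem for all surfaces, by a method which does not rely on any of these spines:

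\begin{theorem}\label{main}
For every $S$ as above, $\T(S)$ has a $\Gamma(S)$-equivariant spine of dimension $\vcd(\Gamma(S))$.
\end{theorem}

Our main tool says that a manifold which is an $\e G$ contains a spine as small as the Bredon cohomological dimension $\ucd(G)$ allows, outside the usual Eilenberg--Ganea range. Its first part places no restriction on the codimensions of the fixed sets.

\begin{theorem}\label{embed}
Let $G$ be a virtually torsion-free group acting smoothly, properly and cocompactly on a manifold $M$, possibly with boundary, which is an $\e G$.
\begin{itemize}
\item[(i)] $M$ has a spine of dimension at most $\max\{3,\ucd(G)\}$.
\item[(ii)] Suppose that $G$ has a cocompact $2$-dimensional $\e G$, and that $\dim M^H\le\min\{3,\dim M-2\}$ for every finite subgroup $H\neq1$. Then $M$ has a spine of dimension at most $2$.
\end{itemize}
\end{theorem}

The proof adapts Wall's arguments on finiteness conditions and geometrical connectivity \cite{wall1,wall2}. We never cancel handles. We only need to realize a basis of a homology group by disjoint discs, and this requires no control of the fundamental groups of the strata.

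To apply Theorem \ref{embed} we show that $\ucd(\Gamma(S))=\vcd(\Gamma(S))$, by sharpening the criterion of \cite[Theorem 3.3]{AMP}. The surface $N_{4,0}$ and the surfaces with $\vcd\le2$ need additional arguments. Theorem \ref{main} has the following immediate consequence, which covers the five open cases above as well as the extended mapping class groups of orientable surfaces.

\begin{corollary}\label{cor:gd}
Every finite index subgroup $G\le\Gamma(S)$ has a cocompact $\e G$ of dimension $\vcd(G)$. In particular, $\ugd(G)=\ucd(G)=\vcd(G)$.
\end{corollary}

Theorem \ref{embed} also applies to symmetric spaces. There, optimal spines were constructed by Ash \cite{ash} for self-adjoint cones and by MacPherson and McConnell \cite{MM} for $\operatorname{Sp}_4(\Z)$; see \cite{lacoste2} for the difficulties with $\operatorname{Sp}_{2g}(\Z)$.

\begin{corollary}\label{cor:arith}
Let $G$ be an arithmetic subgroup of the group of rational points of a connected semisimple algebraic group over $\mathbb Q$, and assume $\vcd(G)\ge3$. Then the associated symmetric space has a $G$-equivariant spine of dimension $\vcd(G)$.
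\end{corollary}

\begin{remark}
Apart from a few small cases, our spines depend on choices. We do not describe them in terms of hyperbolic geometry, and we do not claim that they lie in Thurston's spine.
\end{remark}

\section{Preliminaries}

When the surface is understood we write $\Gamma=\Gamma(S)$ and $\T=\T(S)$. We set
\[D=n-2\chi(\bar S).\]

\subsection{Virtual cohomological dimension}
The group $\Gamma$ is virtually torsion-free. The computations of Harer \cite{harer} and, for non-orientable surfaces, of Ivanov \cite{ivanov} may be stated together as follows.

\begin{theorem}[Harer, Ivanov]\label{harer}
\[\vcd(\Gamma)=\begin{cases}D+1&\text{if $\bar S$ is the sphere},\\ D-1&\text{if }n=0,\\ D&\text{otherwise.}\end{cases}\]
\end{theorem}

\subsection{Teichm\"uller space}
Every finite subgroup $K\le\Gamma$ fixes a point of $\T$ \cite{kerckhoff,CX}. Its fixed set $\T^K$ is the Teichm\"uller space of the orbifold $S/K$, which is a cell \cite[Chapter 13]{thurston}. This is why $\T$ is an $\e\Gamma$. We will use a smooth version of the thick part studied by Ji and Wolpert \cite{JW}.

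\begin{lemma}\label{thick}
$\T$ has an equivariant strong deformation retraction onto a cocompact smooth submanifold $M$, with boundary, of codimension zero.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ such that distinct simple closed geodesics of length at most $\varepsilon$, one-sided or two-sided, are always disjoint. Let $\beta\colon(0,\infty)\to[0,\infty)$ be smooth, zero on $[\varepsilon,\infty)$, with negative derivative on $(0,\varepsilon)$, and tending to infinity at $0$. Put $\phi=\sum_c\beta(\ell_c)$, where $\ell_c$ runs over the length functions of simple closed geodesics. This function is smooth and invariant, and it is proper on $\T/\Gamma$ by Mumford's compactness theorem. The lengths of disjoint geodesics are part of a system of Fenchel--Nielsen coordinates, so $\phi$ has no critical point where it is positive. Take $M=\phi^{-1}[0,1]$, and retract along the gradient of $\phi$ for an invariant metric.
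\end{proof}

\subsection{Riemann--Hurwitz estimates}
Let $K\le\Gamma$ be finite, and realize it by isometries of $S$. The action extends to $\bar S$, and $O=\bar S/K$ is a compact surface whose boundary consists of mirrors. Call a point of $O$ \emph{special} if it is a cone point, a corner point or the image of a puncture. Let $k$ and $l$ be the numbers of special points in the interior and in the boundary of $O$, respectively. Then \cite[Chapter 13]{thurston}
\begin{equation}\label{dim}
m(K):=\dim\T^K=-3\chi(O)+2k+l.
\end{equation}
The Weyl group $WK=N_\Gamma(K)/K$ embeds in the group $\Gamma(O)$ of isotopy classes of homeomorphisms of $O$ preserving the set of special points \cite{BH,zieschang}; see also \cite[Section 2]{CJLS4}. We write $v(K)=\vcd(WK)$. Since $WK$ acts properly on $\T^K$, we have $v(K)\le m(K)$.

\begin{lemma}\label{RH}
Assume that $D\ge0$. Then:
\begin{enumerate}
\item $m(K)\le 2D/|K|+\chi(O)$. If $\chi(O)=2$, then $S$ is orientable and $m(K)$ is even.
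\item $v(K)\le D/|K|+1$. If $S$ is non-orientable, then $v(K)\le D/|K|+1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Riemann--Hurwitz formula, and counting the punctures orbit by orbit, $D/|K|$ equals $-2\chi(O)$ plus one term for each special point. An interior point with isotropy of order $p$ contributes $2-1/p$ if it comes from a puncture, and $2-2/p$, with $p\ge2$, if not. A boundary point with isotropy of order $2p$ contributes half as much. Hence
\begin{equation}\label{rh}
D/|K|\ge-2\chi(O)+k+l/2.
\end{equation}
Together with \eqref{dim}, this gives the inequality in (1). If $\chi(O)=2$, then $\bar S$ is a branched cover of the sphere and $m(K)=2k-6$.

For (2), suppose first that $\chi(O)-k<0$. Let $O$ have $b$ boundary components, of which $b'\le l$ contain special points. Collapsing each of them to a point gives a closed surface $\hat O$ with $k+b$ marked points. This induces a homomorphism from $\Gamma(O)$ to the mapping class group of the marked surface $\hat O$. Its kernel is virtually generated by the twists about the $b'$ boundary components with special points. Put $\delta=1$ if $\hat O$ is a sphere and $\delta=0$ otherwise. Theorem \ref{harer} and \eqref{rh} yield
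\[v(K)\le b'+(k+b)-2(\chi(O)+b)+\delta\le \frac D{|K|}-\frac l2-(b-b')+\delta\le\frac D{|K|}-\frac b2+\delta.\]
If $S$ is non-orientable and $\delta=1$, then $b\ge1$ by (1). Both bounds follow.

Now suppose that $\chi(O)-k\ge0$. Since $S/K$ is hyperbolic, $l>0$. So $O$ is a disc with $k\le1$, or a M\"obius band or an annulus with $k=0$. The group $\Gamma(O)$ is then finite, unless $O$ is an annulus with special points on both boundary components. In that case it is virtually cyclic, and $D/|K|\ge1$ by \eqref{rh}.
\end{proof}

\section{Preliminaries on Bredon cohomological dimension}

Simplicial actions are always taken so that the stabilizer $G_\sigma$ of a simplex fixes it pointwise. If $G$ acts on $X$ and $H\le G$, let $X^{>H}$ be the set of points whose stabilizer strictly contains $H$. The following is all that we need to know about $\ucd$.

\begin{theorem}[{\cite[Theorem 0.1]{LM}, \cite[Theorem 1.1]{DMP}}]\label{DMP}
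For every group $G$ we have $\ucd(G)\le\ugd(G)\le\max\{3,\ucd(G)\}$. If $X$ is a cocompact $\e G$, then $\ucd(G)$ is the largest $j$ such that $H^j_c(X^H,X^{>H})\ne0$ for some finite $H\le G$.
\end{theorem}

\begin{definition}
Let $\mathcal I$ be a set of finite subgroups of $G$. For $H<K$ in $\mathcal I$, let $(H,K)$ be the order complex of $\{L\in\mathcal I\mid H<L<K\}$, and set
\[\mu(H,K)=\sup\{q\mid\widetilde H^{q-2}((H,K);\Z)\ne0\}.\]
Here $\widetilde H^{-1}(\emptyset)=\Z$ and $\sup\emptyset=-\infty$. We also set $\mu(H,H)=0$.
\end{definition}

Thus $\mu(H,K)$ is at most the largest $q$ for which $\mathcal I$ contains a chain $H=K_0<\dots<K_q=K$. The next lemma is a variant of \cite[Theorem 3.3]{AMP}. Its proof is the usual computation of the cohomology of the complement of an arrangement.

\begin{lemma}\label{criterion}
Let $G$ be virtually torsion-free, let $X$ be a cocompact simplicial $\e G$, and suppose that $\mathcal I$ contains the stabilizers of all points of $X$. Then
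\[\ucd(G)\le\max\{\vcd(N_G(K))+\mu(H,K)\mid H\le K\text{ in }\mathcal I\}.\]
\end{lemma}

\begin{proof}
We use Theorem \ref{DMP}. If $H\notin\mathcal I$ then $X^H=X^{>H}$, so let $H\in\mathcal I$. Consider the bounded double complex
\[E^{p,q}=\bigoplus_{H=K_0<\dots<K_q}C^p_c(X^{K_q}),\qquad K_i\in\mathcal I.\]
Its second differential is the alternating sum of all ways of inserting a subgroup after $K_0$; cochains are restricted when it is inserted at the end. For this differential, $E^{p,*}$ splits as a sum over the $p$-simplices $\sigma$ of $X^H$. The summand of $\sigma$ is the shifted augmented cochain complex of the poset $\{L\in\mathcal I\mid H<L\le G_\sigma\}$. This poset is empty if $G_\sigma=H$, and has a largest element otherwise. So the total cohomology of $E$ is $H^*_c(X^H,X^{>H})$.

Now filter $E$ by the order of $K_q$. The filtration is finite, and the associated graded complex is the sum of $C^*_c(X^H)$ and of the complexes $C^*_c(X^K)\otimes\widetilde C^{*-2}((H,K))$ for $K>H$. The group $N_G(K)$ acts properly and cocompactly on the contractible complex $X^K$, so $H^*_c(X^K)$ vanishes above degree $\vcd(N_G(K))$ \cite[VIII.7]{brown}. The K\"unneth formula finishes the proof.
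\end{proof}

Let $\lambda(K)$ be the largest $q$ for which there is a chain of subgroups $1=K_0<\dots<K_q=K$. It is at most the number of prime factors of $|K|$, counted with multiplicity, and $\mu(H,K)\le\lambda(K)-\lambda(H)$.

\begin{lemma}\label{small}
Let $\mathcal I$ consist of all finite subgroups. If $K$ is dihedral of order $8$ or $16$, or is the symmetric group $\mathfrak S_4$, then $\mu(H,K)\le\lambda(K)-1$ for all $H\le K$.
\end{lemma}

\begin{proof}
We may assume $H=1$. Send each subgroup in $(1,K)$ to the intersection of the maximal subgroups containing it. This is a homotopy equivalence onto the poset of non-trivial intersections of maximal subgroups. In the dihedral cases that poset has a least element, so it is contractible. For $\mathfrak S_4$, its non-maximal elements are the normal four-group and the subgroups generated by a transposition or a $3$-cycle. Its order complex is then a graph, so $\mu(1,\mathfrak S_4)\le3=\lambda(\mathfrak S_4)-1$.
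\end{proof}

\begin{remark}\label{attach}
Let $V$ be an orthogonal representation of a finite subgroup $H\le G$, with $\dim V\le d$. Attach $G\times_H D(V)$ along its boundary to a cocompact $G$-CW-complex of dimension at most $d$, where $D(V)$ is the unit disc. By equivariant cellular approximation, the result is $G$-homotopy equivalent to another such complex.
\end{remark}

\section{Proof of Theorem \ref{embed}}

We refer to \cite{RS,zeeman} for piecewise linear topology. The following proposition deals with one orbit type at a time.

\begin{proposition}\label{stratum}
Let $W$ act simplicially, properly and cocompactly on a contractible complex $A$. Let $B$ be an invariant subcomplex such that $A\smallsetminus B$ is a PL $m$-manifold, possibly with boundary, on which $W$ acts freely. Let $d\ge2$, and suppose that $H^j_c(A,B)=0$ for all $j>d$. Assume one of the following:
\begin{itemize}
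\item[(a)] $m\le d+1$;
\item[(b)] $d\ge3$;
\item[(c)] $d=2$, $A$ is a PL manifold, $\dim B\le m-2$, and some contractible $W$-complex is obtained from $B$ by attaching finitely many free orbits of cells of dimension at most $2$.
\end{itemize}
Then every invariant subpolyhedron $Z\subset A$ of dimension at most $d-1$ lies in an invariant subpolyhedron $Y$ of dimension at most $d$ such that $B\cup Y$ is an equivariant strong deformation retract of $A$.
\end{proposition}

\begin{proof}
Since the action is free off $B$, it is enough to make $B\cup Y$ contractible. If $m\le d$ there is nothing to do, so let $m>d$. Subdivide so that $Z$ is a subcomplex and $A\to A/W$ is a map of simplicial complexes which is injective on each simplex. All further subdivisions are lifted from $A/W$. Note that a collapse in $A/W$ which removes no point of $B/W$ lifts to an equivariant deformation retraction.

Let $\Omega$ be a component of $A\smallsetminus B$, with stabilizer $W_\Omega$. The simplices with interior in $\Omega$ span a direct summand $C_*^\Omega$ of $C_*(A,B)$, which is a complex of finitely generated free $\Z W_\Omega$-modules. Its dual over $\Z W_\Omega$ is a summand of $C^*_c(A,B)$, so it is exact, and therefore split, above degree $d$. Dualizing back, we get a split exact sequence
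\begin{equation}\label{split}
0\to C^\Omega_m\to\dots\to C^\Omega_{d+1}\to C^\Omega_d\to Q_\Omega\to0,
\end{equation}
in which $Q_\Omega$ is finitely generated and stably free.

Suppose that $m=d+1$. By \eqref{split}, $H_m(A/W,B/W;\Z/2)=0$, so every component of the manifold $(A\smallsetminus B)/W$ has non-empty boundary. Starting from the boundary, we can collapse all its $m$-simplices one after another, each through an $(m-1)$-face not in $B/W$. This leaves $B$ and the $(d-1)$-skeleton untouched, and proves the proposition in case (a).

From now on $m\ge d+2$. Let $P=B\cup A^{(d-1)}$, and let $U$ be the second derived neighbourhood of $P$. Put $V=\overline{A\smallsetminus U}$ and $L=U\cap V$. Then $V$ is an $m$-manifold in $A\smallsetminus B$, and $L\subset\partial V$ is an $(m-1)$-manifold. As in \cite[Chapter 6]{RS}, $V$ is a union of handles attached successively to $U$, one of index $\dim\sigma$ for each simplex $\sigma\not\subset P$.

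The set $V\cap\Omega$ is a deformation retract of $\Omega\smallsetminus P$, which is connected by general position. It is built on $L\cap\Omega$ by handles of index at least $2$. Hence $L\cap\Omega$ is connected.

\medskip
\noindent{\bf Claim.} For a suitable triangulation, there are finitely many properly embedded PL $d$-discs $(\Delta_i,\partial\Delta_i)\subset(V,L)$, whose translates are pairwise disjoint, such that $U^+=U\cup\bigcup_iW\Delta_i$ is contractible.

\begin{proof}[Proof of the claim]
We first explain how the discs are made. Let $\sigma_1,\dots,\sigma_r$ be oriented $d$-simplices with interior in the same component $\Omega$, repetitions allowed. For each $j$, choose a parallel copy $D^d\times\{x_j\}$ of the core of the handle $D^d\times D^{m-d}$ of $\sigma_j$. Choose also a small boundary-parallel $d$-disc $\Delta^0$ in $V$ with boundary in $L\cap\Omega$, and paths $w_j$ in $L$ from $\partial\Delta^0$ to the boundaries of these copies. We may take all these discs to have disjoint embedded images in $V/W$.

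Their boundaries have codimension $m-d\ge2$ in $L/W$, and $\dim L\ge3$. So, after a small homotopy, the $w_j$ project to disjoint embedded arcs which meet the boundary spheres only at their ends. Thicken each arc to a band $[0,1]\times D^{d-1}$ in $L$ with its ends on the spheres. The bands have positive codimension in $L$, so they can be chosen compatible with the given orientations. The union of the discs and bands is a disc. Pushing its interior off $L$ along a collar gives a properly embedded disc $\Delta$, which embeds in $V/W$ and has two properties:
\begin{itemize}
\item it represents $\sigma_1+\dots+\sigma_r$ in $H_d(A,U)=H_d(A,P)$;
\item if $d=2$ and the bands leave $\partial\Delta^0$ in the given order, then $\partial\Delta$ is freely homotopic in $L$ to $\prod_jw_ja_jw_j^{-1}$, where $a_j$ is the oriented attaching circle of the handle of $\sigma_j$.
\end{itemize}
Any finite number of such discs can be made at once, with disjoint images in $V/W$.

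\smallskip
\noindent{\bf Case (b).} By \eqref{split}, $H_*(A,P)$ is concentrated in degree $d$, where it equals $\bigoplus_\Omega Q_\Omega$. Star one orbit of $m$-simplices meeting $\Omega$ at their barycentres. This enlarges $P$ to a complex $P'$, by coning off the $(d-2)$-skeleton of each simplex of the orbit. Then $H_*(P',P)$ is a non-zero free module concentrated in degree $d-1$. By the exact sequence of $(A,P',P)$, the effect on $Q_\Omega$ is to add a non-zero free summand. After finitely many such subdivisions, every $Q_\Omega$ is free.

Choose a $\Z W_\Omega$-basis of $Q_\Omega$ for one $\Omega$ in each orbit. These bases together form a $\Z W$-basis of $H_d(A,U)$, and we realize its elements by discs $\Delta_i$ as above. Then $H_*(U^+,U)\to H_*(A,U)$ is an isomorphism, so $U^+$ is acyclic. It is simply connected because $d\ge3$ and $P$ contains the $2$-skeleton of $A$. Hence it is contractible.

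\smallskip
\noindent{\bf Case (c).} Let $X$ be the contractible complex in (c), and let $X_1$ be the union of $B$ and the free cells of $X$ of dimension at most $1$. Since $B$ has codimension at least $2$ in the connected manifold $A$, and $m\ge4$, the inclusion of $B$ extends to an equivariant PL embedding of $X_1$ in $A$. After subdividing we may assume $X_1\subset P$.

Now $P$ is obtained from $X_1$ by adding finitely many free orbits of vertices and edges. Enlarge $X_1$ by an invariant forest to a complex $X_1'\subset P$ which contains all the vertices and collapses to $X_1$. For each remaining orbit of edges, choose a loop which runs once through an edge of the orbit and otherwise stays in $X_1'$. Let $\gamma_1,\dots,\gamma_s$ be these loops together with the attaching loops of representatives of the free $2$-cells of $X$. Attaching free orbits of $2$-cells to $P$ along the $\gamma_i$ gives a complex which deformation retracts to $X$, and so is contractible.

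Since $A$ is simply connected, $\pi_1(U)$ is normally generated by the attaching circles of the $2$-handles. Moreover, $P$ has codimension at least $2$ in the manifold $U$, and $U\smallsetminus P$ deformation retracts to $L$. So $\pi_1(L)\to\pi_1(U)$ is onto. Each $\gamma_i$ is therefore freely homotopic in $U$ to a product $\prod_jw_ja_jw_j^{-1}$ with all $w_j$ in $L$. The corresponding discs $\Delta_i$ make $U^+$ contractible.
\end{proof}

It remains to reduce the dimension of $U^+$. The polyhedron $U/W$ collapses to $P/W$. Triangulate $U^+/W$ so that the discs are subcomplexes and this collapse is simplicial, and arrange the elementary collapses in order of decreasing dimension \cite[Chapter 3]{zeeman}. Perform only those which remove a simplex of dimension at least $d+1$ together with a free face. They remove no simplex of dimension less than $d$, and the discs meet $U$ in dimension $d-1$. So they are also collapses of $U^+/W$. What remains lifts to a contractible polyhedron $B\cup Y$ with $\dim Y\le d$ and $Y\supset A^{(d-1)}\supset Z$.
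\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Put $d=\max\{3,\ucd(G)\}$ in (i) and $d=2$ in (ii). Let $G_0$ be a torsion-free normal subgroup of finite index. Lift to $M$ a smooth $G/G_0$-equivariant triangulation of $M/G_0$ \cite{illman}. The fixed sets are then subcomplexes and PL manifolds.

Let $H_1,\dots,H_s$ represent the conjugacy classes of point stabilizers, listed by non-decreasing order. Let $M_i$ be the subcomplex of points whose stabilizer is conjugate to some $H_j$ with $j\ge i$. We construct invariant subpolyhedra $Y_i$ of dimension at most $d$ such that $M_i\cup Y_i$ is an equivariant strong deformation retract of $M$. We start with $Y_1=\emptyset$. Since $M_{s+1}=\emptyset$, the required spine will be $Y_{s+1}$.

Given $Y_i$, replace it by the closure of $Y_i\smallsetminus M_i$, so that $\dim(Y_i\cap M_i)\le d-1$. Write $H=H_i$ and set
\[W=N_G(H)/H,\qquad A=M^H,\qquad B=M^{>H},\qquad Z=A\cap Y_i.\]
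By Theorem \ref{DMP}, $H^j_c(A,B)=0$ for $j>d$. In (i), condition (b) of Proposition \ref{stratum} holds. In (ii), condition (a) holds if $H\ne1$. If $H=1$ in (ii), take a cellular $G$-homotopy equivalence $f\colon X\to M$ from a cocompact $2$-dimensional $\e G$. It restricts to a homotopy equivalence $X^{>1}\to B$. So the complex obtained by gluing $X$ to $B$ along this restriction is contractible, and (c) holds.

The proposition thus gives a $W$-equivariant strong deformation retraction of $A$ onto some $B\cup Y$ with $Y\supset Z$. We have $A\cap M_{i+1}=B$ and $M_i\smallsetminus M_{i+1}=G\times_{N_G(H)}(A\smallsetminus B)$. Hence the deformation extends $G$-equivariantly to $M_i\cup Y_i$, as the identity on $M_{i+1}\cup Y_i$. Put $Y_{i+1}=Y_i\cup GY$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arith}]
The symmetric space $X$ is an $\e G$. It is the interior of the Borel--Serre bordification, a smooth manifold with corners on which $G$ acts properly and cocompactly \cite{BS}. Rounding the corners and removing an invariant collar gives a cocompact manifold $M\subset X$ onto which $X$ equivariantly deformation retracts. The group $G$ maps with finite kernel onto a lattice in the isometry group of $X$. Lacoste \cite{lacoste1}, extending \cite{ADMS}, proved that $\ugd=\vcd$ for all such lattices. Now apply Theorem \ref{embed}(i).
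\end{proof}

\section{Proof of Theorem \ref{main}}

Throughout this section $d=\vcd(\Gamma)$, and $M$ is the manifold of Lemma \ref{thick}, triangulated as above. The quotient by the hyperelliptic involution identifies $\T(S_{2,0})$ with $\T(S_{0,6})$, and $\T(S_{1,2})$ with $\T(S_{0,5})$. In both cases the first mapping class group acts, with finite kernel, through a finite index subgroup of the second \cite{BH}.

We begin with two constructions of abstract models. The first is the argument of Andreotti and Frankel \cite{AF}, carried out equivariantly.

\begin{lemma}\label{stein}
If $S=S_{g,n}$ with $g\le1$, then there is a cocompact $\e\Gamma$ of dimension $d$.
\end{lemma}

\begin{proof}
Here $d=\dim_{\mathbb C}\T$. Let $\Gamma_0$ consist of the orientation-preserving classes which fix every puncture and act trivially on $H_1(\bar S;\Z/3)$. It is a torsion-free normal subgroup of finite index, and $X=\T/\Gamma_0$ is a smooth affine variety. Indeed, for $g=0$ it is the complement of a hyperplane arrangement. For $g=n=1$ it is an open modular curve. Each further puncture replaces $X$ by the complement of a non-empty set of disjoint sections in a family of elliptic curves over $X$, and such a complement is affine over $X$.

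The finite group $F=\Gamma/\Gamma_0$ acts on $X$ by regular and conjugate-regular maps. Take a closed embedding of $X$ in $\mathbb C^N$, and sum the $F$-translates of $\|z\|^2$. The sum is invariant, proper and strictly plurisubharmonic. Being semialgebraic, it has finitely many critical values, so a large sublevel set is an equivariant deformation retract of $X$. On that set, perturb it to an invariant Morse function which is still strictly plurisubharmonic \cite{wasserman}. All indices are then at most $d$. By equivariant Morse theory \cite{wasserman} and Remark \ref{attach}, $X$ is $F$-homotopy equivalent to a finite $F$-CW-complex of dimension at most $d$. Its universal cover is the required model.
\end{proof}

\begin{lemma}\label{N14}
If $S=N_{1,4}$, then there is a cocompact $\e\Gamma$ of dimension $2$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of four-element subsets of $\RP$. Consider the pairs formed by a point of $\T$ and a conformal identification of $\bar S$ with the round $\RP$. They form a principal $\SO(3)$-bundle over $\T$, which is also a regular cover of $\mathcal C$ with group $\Gamma$. So $\SO(3)$-invariant submanifolds of $\mathcal C$ determine $\Gamma$-invariant submanifolds of $\T$ of the same codimension, and equivariant deformations of the former induce equivariant deformations of the latter.

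Write $\mathcal C=\mathcal C_0\sqcup\mathcal C_1\sqcup\mathcal C_2$, where $\mathcal C_i$ consists of the sets whose largest collinear subset has $i+2$ points. Then $\mathcal C_i$ is a submanifold of codimension $i$, closed in $\mathcal C_0\cup\dots\cup\mathcal C_i$. Each $\mathcal C_i$ equivariantly deformation retracts to a single $\SO(3)$-orbit:
\begin{itemize}
\item We have $\mathcal C_0=\operatorname{PGL}_3(\R)/\mathfrak S_4$, where $\mathfrak S_4<\SO(3)$ is the stabilizer of the four diagonals of a cube. Use the polar decomposition.
\item In $\mathcal C_1$ and $\mathcal C_2$, give the $r$ collinear points angular coordinates $\theta_1<\dots<\theta_r<\theta_1+\pi$ on their line. Move them linearly to the equally spaced tuple with the same sum; this does not depend on the choice of coordinates. In $\mathcal C_1$, also move the fourth point along the shortest geodesic to the pole of the line.
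\end{itemize}
The corresponding submanifolds $\T_0,\T_1,\T_2$ of $\T$ therefore deformation retract to single $\Gamma$-orbits. Using invariant tubular neighbourhoods, we see that up to equivariant homotopy $\T$ is built from one orbit of points by attaching an orbit of normal discs of $\T_1$, and then an orbit of normal discs of $\T_2$. Now use Remark \ref{attach}.
\end{proof}

These two models allow us to treat the closed non-orientable surface of genus four, by cutting its Teichm\"uller space along the hyperelliptic locus.

\begin{lemma}\label{N4}
If $S=N_{4,0}$, then $\ucd(\Gamma)\le3$.
\end{lemma}

\begin{proof}
Here $D=4$ and $\dim\T=6$. The orientation double cover of $X\in\T$ is a Riemann surface $\widetilde X$ of genus $3$ with a free antiholomorphic involution $\tau$. The stabilizer of $X$ in $\Gamma$ is the group of holomorphic automorphisms of $\widetilde X$ commuting with $\tau$.

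Suppose that $\widetilde X$ is hyperelliptic. Its hyperelliptic involution descends to an involution $\iota$ of $X$. The surface $X/\iota$ is the quotient of the Riemann sphere by an antiholomorphic involution which permutes the eight branch points freely. So it is a disc or a projective plane, with $k=4$ and $l=0$. By \eqref{dim}, $\T^\iota$ is a hypersurface, which we call a \emph{wall}, and $\iota$ acts as a reflection in it. The stabilizer $E$ of the wall is the centralizer of $\iota$, and $E/\langle\iota\rangle$ embeds in $\Gamma(S_{0,5})$ or in $\Gamma(N_{1,4})$. By Lemmas \ref{stein} and \ref{N14},
\begin{equation}\label{wall}\ugd(E)\le2.\end{equation}

The walls are closed, connected and locally finite. They are pairwise disjoint because the hyperelliptic involution is unique, and each separates the simply connected manifold $\T$. So their dual graph is a tree. Let $C$ be a \emph{chamber}, that is, a component of the complement of the walls, and let $G$ be its stabilizer. We claim that $\ugd(G)\le3$.

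A reduced word of length $r$ in the reflections in the walls of $C$ moves $C$ a distance $r$ in the tree, and every chamber is reached in this way. So these reflections generate a group acting simply transitively on the chambers. The resulting folding map $\T\to\overline C$ is a $G$-equivariant retraction which preserves $M$. Hence $M\cap\overline C$ is an $\e G$. It is cocompact, since an element of $\Gamma$ taking a point of $C$ into $C$ lies in $G$.

Let $K\le G$ be finite. It fixes a point of $\overline C$. If this point lies on a wall, then $K$ preserves the wall and its sides. So in any case $K$ fixes some $X\in C$. The canonical model of $\widetilde X$ is a smooth real plane quartic $\{f=0\}$ with no real points, so $f$ is a definite form. The group $K$ acts faithfully by real projective transformations, and we may assume $K<\SO(3)$. It preserves $f$, because $f$ is definite. A quartic form invariant under a rotation of order at least $5$ about the $z$-axis is a quadratic form in $x^2+y^2$ and $z^2$, and so is reducible over $\mathbb C$. Hence all elements of $K$ have order at most $4$.

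Lemmas \ref{RH}(2) and \ref{small} now give the following bounds, where $\mathcal I$ is the set of all finite subgroups of $G$:
\[\begin{array}{c|c|c|c|c|c}
K&1&\Z/2,\ \Z/3&\Z/4,\ (\Z/2)^2,\ \mathfrak S_3&\text{dihedral of order }8&\mathfrak A_4,\ \mathfrak S_4\\ \hline
v(K)\le&3&2&1&1&0\\
\mu(H,K)\le&0&1&2&2&3
\end{array}\]
Since $\vcd(N_G(K))\le v(K)$, Lemma \ref{criterion} and Theorem \ref{DMP} prove the claim.

Finally, the product of $\T$ with the barycentric subdivision of the tree is an $\e\Gamma$. Over each vertex and edge, replace $\T$ by a model of least dimension for the stabilizer, and glue these by equivariant mapping cylinders. The vertex stabilizers are stabilizers of chambers or of walls, and the edge stabilizers are subgroups of stabilizers of walls. By the claim and \eqref{wall}, we obtain an $\e\Gamma$ of dimension at most $3$.
\end{proof}

\begin{proposition}\label{cd}
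If $d\ge3$, then $\ucd(\Gamma)=d$.
\end{proposition}

\begin{proof}
Only the upper bound needs proof. We distinguish two cases.

\medskip
\noindent{\bf CASE 1: $d\ge5$.} We apply Lemma \ref{criterion} with $\mathcal I$ the set of stabilizers of points of $M$. It is enough to show that $v(K_q)+q\le d$ for every chain $K_0<\dots<K_q$ in $\mathcal I$. Note that $|K_i|\ge2^i$ and $0\le D\le d+1$. The case $q=0$ is clear. If $q=1$ or $q=2$, then Lemma \ref{RH}(2) gives
\[v(K_q)+q\le\lfloor(d+1)/2^q\rfloor+1+q\le d.\]

Let $q\ge3$. As $K_i$ is the full stabilizer of a point, $\T^{K_{i+1}}$ is a proper closed submanifold of the connected manifold $\T^{K_i}$. So the dimensions $m(K_i)$ strictly decrease, and
\[v(K_q)+q\le m(K_q)+q\le m(K_3)+3.\]
By Lemma \ref{RH}(1), $m(K_3)\le\lfloor(d+1)/4\rfloor+\chi(O)$, where $O=\bar S/K_3$. The right-hand side is at most $d-3$ unless $d=5$ and $\chi(O)=2$. In that case $m(K_3)$ is even and at most $3$, so again $m(K_3)\le d-3$.

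\medskip
\noindent{\bf CASE 2: $d\in\{3,4\}$.} If $S$ is orientable, then it has genus at most one or is $S_{2,0}$, and the result follows from Lemma \ref{stein}. By Lemma \ref{N4}, there remain $N_{1,5}$, $N_{2,3}$, $N_{3,1}$, for which $D=d=3$, and $N_{1,6}$, $N_{2,4}$, $N_{3,2}$, for which $D=d=4$.

We apply Lemma \ref{criterion} with $\mathcal I$ the set of all finite subgroups. There is nothing to check for $K=1$. If $1\le\lambda(K)\le d$, then Lemma \ref{RH}(2) gives
\[v(K)+\mu(H,K)\le\left\lfloor\frac d{2^{\lambda(K)}}+\frac12\right\rfloor+\lambda(K)\le d.\]
So we only have to consider subgroups with $\lambda(K)>d$.

\smallskip
\noindent{\bf (2a: $g=3$.)} Here $K$ embeds in $\Gamma(N_{3,0})\cong\operatorname{GL}_2(\Z)$ \cite{BC}. Hence $|K|\le12$ and $\lambda(K)\le3$.

\smallskip
\noindent{\bf (2b: $g=2$.)} Here $K$ acts by isometries on a flat Klein bottle. Isometries preserve the direction of the glide axes, so point stabilizers have order at most $4$. Hence $|K|\le4n=4d$, which gives $\lambda(K)\le d$.

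\smallskip
\noindent{\bf (2c: $g=1$.)} Here $K<\SO(3)$ preserves a set of $n=d+2$ points of $\RP$. Apart from its axis, every orbit of a rotation of order $p$ has at least $p/2$ points, so $p\le2n\le12$. The list of finite subgroups of $\SO(3)$ shows that $\lambda(K)\le4$, which settles $n=6$. Let $n=5$ and $\lambda(K)=4$. All orbits of the icosahedral group have at least six points, and $p\le10$. So $K$ is $\mathfrak S_4$ or is dihedral of order $16$. Then $v(K)=0$ by Lemma \ref{RH}(2), and $\mu(H,K)\le3$ by Lemma \ref{small}.
\end{proof}

In the smallest cases we write down a spine directly. Suppose that a space is the complement of a subcomplex in a complex of convex cells. It then deformation retracts onto its \emph{dual complex}, the subcomplex of the barycentric subdivision spanned by the barycentres of the cells that were not removed. This retraction commutes with all automorphisms of the pair that are affine on cells.

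\begin{lemma}\label{explicit}
Theorem \ref{main} holds for $S_{0,4}$, $S_{1,1}$, $N_{3,0}$, $N_{1,3}$, $N_{2,1}$ and $N_{2,2}$.
\end{lemma}

\begin{proof}
We have $d=2$ for $N_{2,2}$ and $d=1$ for the others. For $S_{0,4}$ and $S_{1,1}$, the space $\T$ is the Farey complex minus its vertices, and the dual complex is a tree.

The surface $N_{3,0}$ has a unique one-sided simple closed geodesic with orientable complement. Cutting along it identifies $\T$ with the space of marked hyperbolic one-holed tori with geodesic boundary. By the arc complex description of the latter \cite{luo}, $\T$ is equivariantly homeomorphic to the product of the Farey complex minus its vertices with $(0,\infty)$, with trivial action on the last factor. So the same tree is a spine.

For $N_{1,3}$, let $\Pi$ be the space of triples of pairwise non-parallel unit vectors in $\R^3$, modulo $\SO(3)$. By uniformization, $\T$ is the universal cover of $\Pi$, and $\Gamma$ acts as the group of lifts of the signed permutations of the three vectors. The Gram matrices of triples of unit vectors form a convex body in $\R^3$, with the origin in its interior, on which signed permutations act linearly. Its boundary corresponds to coplanar triples. The triples containing two parallel vectors give the six edges of the inscribed tetrahedron with vertices $(a,b,c)\in\{\pm1\}^3$, $abc=1$. Radial rescaling maps the body equivariantly onto this tetrahedron and fixes the edges. Recording the sign of the determinant, we identify $\Pi$ with the double of the tetrahedron minus its $1$-skeleton. The dual complex is a finite graph, and its lift to $\T$ is a spine.

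Finally, consider the Klein bottle
\[\R^2/\langle(x,y)\mapsto(x+1,-y),\ (x,y)\mapsto(x,y+1)\rangle.\]
Its conformal structures are represented by the metrics $dx^2+t^2dy^2$ with $t>0$. For every $t$, the isometries are induced by the maps $(x,y)\mapsto(\pm x+a,\pm y+b)$ with $a\in\R$ and $2b\in\Z$. Thus $\T(N_{2,1})$ has coordinates $(t,y)$, and the line $t=1$ is a spine.

For two marked points with lifts $(x_1,y_1)$ and $(x_2,y_2)$, use the coordinates
\[(u_1,u_2,u_3)=(x_2-x_1,\ y_1-y_2,\ y_1+y_2).\]
Changes of lift, isometries and the exchange of the two points generate a cocompact group $F$ of symmetries of the unit cubical tiling of $\R^3$. The two points coincide exactly on
\[\Lambda=\{u_1\in2\Z,\ u_2\in\Z\}\cup\{u_1\in2\Z+1,\ u_3\in\Z\}.\]
So $\T(N_{2,2})$ is the universal cover of $(0,\infty)\times(\R^3\smallsetminus\Lambda)$, and $\Gamma$ acts as the group of lifts of $F$, preserving $t$. The set $\Lambda$ is a union of edges of the tiling which contains every vertex. Hence the dual complex of $\R^3\smallsetminus\Lambda$ has dimension $2$, and its lift to the slice $t=1$ is a spine.
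\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
No spine has dimension less than $d$, and by Lemma \ref{thick} a spine of $M$ is a spine of $\T$. If $d\ge3$, the theorem follows from Proposition \ref{cd} and Theorem \ref{embed}(i).

If $d=2$, then $S$ is one of $S_{0,5}$, $S_{1,2}$, $N_{1,4}$ and $N_{2,2}$. Let $K\ne1$ be a finite subgroup. For $S_{0,5}$ we have $D=1$ and $\dim\T=4$, and Lemma \ref{RH}(1) gives $m(K)\le2$. For $N_{1,4}$ we have $D=2$ and $\dim\T=5$, and it gives $m(K)\le3$. By Lemmas \ref{stein} and \ref{N14}, Theorem \ref{embed}(ii) applies to both surfaces. The spine for $S_{0,5}$ also serves for $S_{1,2}$. Lemma \ref{explicit} covers $N_{2,2}$, as well as every surface with $d=1$.

If $d=0$, then $\Gamma$ is finite. The inclusion of a fixed point in $M$ is then an equivariant homotopy equivalence, and that point is a spine.
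\end{proof}

\end{document}
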